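# Birational invariance of the descendent GW/PT correspondence, and degeneration with arbitrary insertions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Maulik and Ranganathan proved that the logarithmic GW/PT correspondence on the strata of a degeneration implies the correspondence on the smooth fibre, for insertions that extend over the total space. For double point degenerations we remove the restriction on insertions, and we assume only the absolute correspondence on the strata. The same method shows that the full descendent correspondence is a birational invariant of smooth projective threefolds. We deduce it for all Fano threefolds, all complete intersections in products of projective spaces, and all threefolds with a smooth minimal model.

## 1. Introduction

Varieties are complex and may be disconnected. Threefolds and surfaces are smooth and projective unless stated otherwise. Cohomology is rational, and Koszul signs are understood. Curve classes are taken modulo torsion, with invariants summed over their lifts.

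For a threefold $X$ and $\gamma\in H^*(X^r)$, let $\tau_{\mathbf k}(\gamma)$ be the linear extension of $\tau_{k_1}(\gamma_1)\cdots\tau_{k_r}(\gamma_r)$. Put $d_\beta=c_1(X)\cdot\beta$ and $s=(-q)^{1/2}$, and set

$$Z_{\rm PT}(X|\tau)_\beta=s^{-d_\beta}\sum_n q^n\int_{[P_n(X,\beta)]^{\rm vir}}\tau\ \in\mathbb K_{\rm PT}=\mathbb C((s)),$$

$$Z_{\rm GW}(X|\tau)_\beta=(-iu)^{d_\beta}\sum_g u^{2g-2}\,\langle\overline\tau\rangle'_{g,\beta}\ \in\mathbb K_{\rm GW}=\mathbb C((u)).$$

The prime denotes disconnected invariants without contracted connected components. The bar is the Pandharipande–Pixton transformation, recalled in §2.

Two such series **match** if they come from a single element of $\mathbb C(s)$, where $s=e^{iu/2}$. Call $X$ **good** if its two series match for all $\beta$ and all insertions. This is the rationality conjecture together with the descendent GW/PT conjecture ([PP2, Conjectures 1 and 2]; [MR1, §5] with empty boundary). Call a surface $S$ good if $S\times\mathbb P^1$ is good.

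### Previous results

* Maulik and Ranganathan [MR1, Theorems B and C] treat simple normal crossings (snc) degenerations. The logarithmic invariants of the strata determine the invariants of the smooth fibre, and the logarithmic correspondence passes to the smooth fibre. Both statements require insertions that come from the total space.
* Toric threefolds are good [PP1]. The correspondence holds for even insertions on Fano and Calabi–Yau complete intersections in products of projective spaces [PP2]. Fano complete intersections in $\mathbb P^n$ are good [Ob]. Some further Fano families are treated in [LiWa] using conifold transitions.
* Pardon [Par] proved the correspondence for primary insertions when $-K_X$ is nef. The primary logarithmic correspondence holds for toric pairs [MR3].
* Rationality of the descendent PT series is known for Fano threefolds [AJ, KM].

In March 2026, [MR3] described the descendent conjectures as largely open and named the case of all Fano threefolds as a basic aim.

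### New results

A *double point degeneration* is a projective family $\mathcal Y$ over a pointed curve, with smooth total space and reduced special fibre $A\cup_DB$, where $A$ and $B$ are smooth and meet transversally along $D$. We restrict it to a small disc and write $Y_t$ for a smooth fibre.

**Theorem 1.** *Let $\mathcal Y$ be a double point degeneration of threefolds.*

*(a) If $A$, $B$ and $\mathbb P(\mathcal N_{D/A}\oplus\mathcal O)$ are good, then $Y_t$ is good.*

*(b) With no hypothesis, all descendent PT invariants of $Y_t$ are determined by the absolute PT invariants of these three threefolds and by the classical topology and Hodge theory of the family.*

Both parts include vanishing cohomology and hold for each individual curve class. No relative or logarithmic correspondence is assumed.

**Theorem 2.** *Goodness is a birational invariant of smooth projective threefolds.*

The hypothesis of Theorem 1(a) therefore just says that the strata $A$, $B$ and $D$ are good.

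**Theorem 3.** *A threefold is good if it is birational to one of the following:*

*(a) a smooth Fano threefold;*

*(b) a smooth complete intersection of any multidegree in a product of projective spaces;*

*(c) a smooth projective threefold with nef canonical class.*

Part (a) includes every rational threefold. Part (b) allows odd insertions and canonical classes of mixed sign.

We do not prove the logarithmic conjecture itself, nor Theorem 1 for arbitrary snc degenerations. Proposition 8 covers the snc degenerations given by general pencils $f_1\cdots f_k=tf$.

### Method

Schematically, the degeneration formula gives

$$Z(Y_t)=Z(A)\cdot Z\big(\mathbb P(\mathcal N_{D/A}\oplus\mathcal O)\big)^{-1}\cdot Z(B).$$

This is a product of matrices indexed by descendents. It has the same form in both theories, so relative invariants never have to be compared. We reach vanishing cohomology through explicit two-point classes that are compatible with this identity.

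Recovering relative invariants from descendents goes back to [MP, HLR]. A scalar version of the cancellation above appears in [LP]. Invariant theory was applied to vanishing cohomology in [ABPZ, Ob], and [MR2] treats vanishing cohomology in GW theory for snc degenerations.

## 2. Tools

**The bar.** The universal matrix $\widetilde{\mathsf K}_{\alpha,\hat\alpha}\in\mathbb Q[i,c_1,c_2,c_3]((u))$ of [PP1] is indexed by nonempty partitions. The insertion $\overline{\tau_{\mathbf k}(\gamma)}$ is a sum over set partitions $\mathcal P$ of $\{1,\dots,r\}$ and over partitions $\hat\alpha_S$ for $S\in\mathcal P$. Each term is formed as follows.

1. Restrict $\gamma$ to the diagonal $X^{\mathcal P}$.
2. Multiply the $S$-th factor by $\widetilde{\mathsf K}_{\alpha_S,\hat\alpha_S}(c(T_X))$, where $\alpha_S=(k_j+1)_{j\in S}$.
3. Push forward along the diagonal that repeats the $S$-th point $\ell(\hat\alpha_S)$ times.
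4. Attach $\psi^{a-1}$ for each part $a$ of each $\hat\alpha_S$.

We use the following property [PP1, Theorem 2 and §7].

> **(T)** The only nonzero entries with $|\hat\alpha|\ge|\alpha|$ are $\widetilde{\mathsf K}_{(a),(a)}=(iu)^{1-a}$.

Toric threefolds are good [PP1, Theorem 7]. Goodness is constant in connected smooth projective families. A disjoint union is good if and only if its components are.

**Marked relative invariants** [Ob, §§2–5]. For a smooth pair $(A,D)$, let $(A,D)^I$ be the smooth space of $I$-labelled points on expansions of $A$. It has forgetful maps, and $(A,D)^1=A$, $(A,D)^2={\rm Bl}_{D\times D}(A\times A)$.

We expand all components of $D$ simultaneously, with one $\mathbb G_m$ for each level [ACFW]. With this convention, the constructions and proofs that [Ob] writes for connected $D$ make no reference to the components of $D$.

For $T\in\{{\rm PT},{\rm GW}\}$, define $V^T=\bigoplus_{d\ge0}V^T_d$ by

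$$V_d^{\rm PT}=H^*({\rm Hilb}^dD)\otimes\mathbb K_{\rm PT},\qquad V_d^{\rm GW}=\bigoplus_{|\mu|=d}H^*(D^{\ell(\mu)})^{{\rm Aut}\,\mu}\otimes\mathbb K_{\rm GW}.$$

These two spaces have the same finite dimension, by Göttsche's formula. For $\gamma\in H^*((A,D)^I)$, pushing forward along the boundary evaluation gives vectors

$$Z_T(A,D|\tau_{\mathbf k}(\gamma))_\beta\in V^T_{D\cdot\beta}.$$

We normalize these with $d_\beta-D\cdot\beta$ in place of $d_\beta$. On the GW side the bar is included, formed with relative diagonals and $T_A(-\log D)$.

A double point degeneration has an analogous smooth space $\mathcal Y^{[I]}$. Its general fibre is $Y_t^I$. Its special fibre is snc, with components $(A,D)^{I_A}\times(B,D)^{I_B}$ for $I=I_A\sqcup I_B$.

**Degeneration formula** [Li, LW, Ob]. There are nondegenerate pairings on the spaces $V_d^T$ such that, for $\gamma\in H^*(\mathcal Y^{[I]})$,

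$$\sum_\beta Z_T(Y_t|\tau_{\mathbf k}(\gamma))_\beta=\sum_{I_A\sqcup I_B=I}\ \sum_{\beta_A,\beta_B}\big\langle Z_T(A,D|\tau_{\mathbf k_A}(\gamma_A))_{\beta_A},\,Z_T(B,D|\tau_{\mathbf k_B}(\gamma_B))_{\beta_B}\big\rangle.\tag{1}$$

Here $\beta$ and $\beta_A+\beta_B$ have a fixed image in $H_2(\mathcal Y)$. The symbol $\gamma_A\otimes\gamma_B$ stands for the Künneth decomposition of the restriction of $\gamma$ to the component. The formula comes from an identity of cycles on the special fibre, so $\gamma$ need only be defined over the disc.

The compatibility of (1) with the bar is in [Ob, §5]. It holds because the bar can be formed on $\mathcal Y^{[I]}$ using the relative logarithmic tangent bundle. The diagonals are transverse to the components of the special fibre, and coincident points lie on the same side of $D$.

## 3. Caps

Let $\mathcal N$ be a vector bundle of rank $c\ge1$ on a smooth projective variety $Z$ of dimension $3-c$. Its **cap** is the pair

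$$(W,E)=(\mathbb P(\mathcal N\oplus\mathcal O),\mathbb P(\mathcal N)),$$

with projection $\pi$ and zero section $\iota:Z\to W$. A **probe** is a monomial $\lambda$ in the insertions $\tau_a(\iota_*\gamma)$, $\gamma\in H^*(Z)$. Put

$$f^d_\lambda=\sum_{\pi_*\beta=0,\ E\cdot\beta=d}Z_T(W,E|\lambda)_\beta\in V^T_d.$$

**Lemma 4.** *For every $K$, the vectors $(f_\lambda^0,\dots,f_\lambda^K)$ span $V^{\rm GW}_{\le K}$. If $c=1$, the same holds in PT theory.*

*Proof.* The image of $\iota_*$ is an ideal, and $Z$ is disjoint from $E$. The Künneth decomposition on powers of $Z$ therefore writes a barred probe as a combination of unbarred probes. By (T), this transformation is triangular and invertible. So we may drop the bar. We also drop the normalizing factor, which depends only on $d$.

Identify $V^{\rm GW}_{\le K}$ with $\mathfrak F((u))$. Here $\mathfrak F$ is the free supercommutative $\mathbb C$-algebra on one copy of $H^*(E)$ in each weight $m\ge1$, truncated above weight $K$. The product rule for disconnected relative invariants [AF, Proposition 4.14] gives, for $\lambda=\lambda_1\cdots\lambda_n$,

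$$f_\lambda=\exp(f^{\rm conn}_\emptyset)\sum_{\mathcal P}\pm\prod_{S\in\mathcal P}f_S^{\rm conn},\qquad f_S^{\rm conn}\in u^{-2}\mathfrak F_{>0}[[u]].$$

The exponential is a unit. After dividing by it, $u^{2n}f_\lambda$ is a power series with constant term $\prod_j\varphi(\lambda_j)$, where $\varphi$ denotes the connected genus zero contribution.

It therefore suffices to show that the elements $\varphi(\tau_a(\iota_*\gamma))$ generate $\mathfrak F$. Since $\mathfrak F_{>0}$ is nilpotent, it suffices that their linear parts span the space of generators.

The linear parts are the invariants with a single contact point. Let $h=c_1(\mathcal O_E(1))$, let $0\le j<c$, and let $\gamma'\in H^*(Z)$. The genus zero moduli space in a fibre class fibres over $Z$, so

$$\langle\tau_a(\iota_*\gamma)\,|\,(m,h^j\gamma')\rangle_0=\int_Z\gamma\gamma'\kappa_{a,m,j},\qquad\kappa_{a,m,j}\in H^{2(a-a')}(Z),\quad a'=cm-1-j.$$

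This vanishes for $a<a'$. For $a=a'$, the class $\kappa_{a,m,j}$ is the corresponding invariant of $(\mathbb P^c,\mathbb P^{c-1})$, which equals $m^j/(m!)^c\ne0$ [HLR, §7].

The map $(m,j)\mapsto a'$ is a bijection from the pairs with $m\le K$ to $\{0,\dots,cK-1\}$. The matrix of linear parts is thus block triangular. Its diagonal blocks are nonzero multiples of the Poincaré pairing of $Z$, so it is invertible.

Now take $c=1$ in PT theory. The lowest term in $q$ of $f_\lambda^d$ comes from the moduli space ${\rm Hilb}^dE$, which is smooth of the expected dimension. On it, probes become monomials in the Künneth components of the Chern character of the universal subscheme. These classes generate the cohomology ring [LQW], so the $f_\lambda^d$ span $V_d^{\rm PT}$. Finally, multiplying $\lambda$ by $\tau_0(\iota_*1)$ multiplies $f^d_\lambda$ by $d$. This separates the different degrees. ∎

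## 4. Eliminating relative invariants

We use four pairs $(A,D)$, $(A',D)$, $(B,D)$, $(B',D)$. For each $C\in\{A,A'\}$ and $C'\in\{B,B'\}$ there will be a degeneration with special fibre $C\cup_DC'$. Write $C\#C'$ for its smooth fibre. There are two situations.

**(I)** The degeneration to $A\cup_DB$ is the given family $\mathcal Y$, and $B'$ is the cap of $\mathcal N_{D/A}$. Thus $A\#B=Y_t$ and $A\#B'=A$.

**(II)** $A={\rm Bl}_ZX$ for a point or smooth curve $Z$, and $D$ is the exceptional divisor. We take $B$ to be the cap of $\mathcal N_{D/A}$ and $B'$ the cap of $\mathcal N_{Z/X}$. Thus $A\#B={\rm Bl}_ZX$ and $A\#B'=X$.

In both situations, $A'$ is the cap of $\mathcal N_{D/B}=\mathcal N_{D/B'}$, and $D_0$ denotes its zero section. Thus $A'\#B=B$ and $A'\#B'=B'$. Apart from $\mathcal Y$, all these families are deformations to the normal cone.

For $r=1,2$, a **compatible $r$-point class** consists of classes $\theta_C\in H^*((C,D)^r)$ on the four pairs, together with a lift to the $r$-point space of each of the four degenerations. The lift must restrict to $\theta_C$ and $\theta_{C'}$, and, when $r=2$, to zero on $C\times C'$ and $C'\times C$.

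For $r=1$, Mayer–Vietoris shows that lifts exist whenever the four restrictions to $D$ agree. In particular, classes pushed forward from the zero section of a cap extend by zero to compatible classes.

Define compatible divisor classes $H$ and $G$, with their natural lifts, and an integer $m$:

* In (I), $H$ is relatively ample on $\mathcal Y$ and is pulled back from $D$ on the caps. We take $G=0$ and $m=0$.
* In (II), $H$ is pulled back from an ample class on $X$. The class $G$ is the zero section of $B$, extended by zero, and $m$ is arbitrary. On $A\#B$, the class $G$ is the exceptional divisor.

**Proposition 5.** *Suppose that $B$, $B'$ and $A\#B'$ are good. Let $O_1,\dots,O_p$ be descendents of homogeneous compatible one- or two-point classes, and let $J$ be a compatible one-point class of degree 2. Then, for all $e,n\ge0$, the series*

$$\sum_{H\cdot\beta=e,\ G\cdot\beta=m}(J\cdot\beta)^n\,Z_T(A\#B\,|\,O_1\cdots O_p)_\beta$$

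*match.*

*Proof.* Let $x_j$ be a variable with the parity of $O_j$. Let $R$ be the supercommutative algebra

$$R=\mathbb Q[z,y,x_1,\dots,x_p]/(z^{e+1},y^{n+1},x_1^2,\dots,x_p^2).$$

Its maximal ideal $\mathfrak m$ is nilpotent. Put

$$[C|\lambda]_\beta=z^{H\cdot\beta}\exp(yJ\cdot\beta)\,Z_T\Big(C,D\,\Big|\,\lambda\prod_j(1+x_jO_j)\Big)_\beta.$$

For a probe $\lambda$ on $B'$, and a pair $\rho=(d,\nu)$ with $d\ge0$ and $\nu$ a probe on $A'$, define

$$a=\sum_\beta[A|1]_\beta,\quad a'_\rho=\sum_{D_0\cdot\beta=d}[A'|\nu]_\beta,\quad b=\sum_{G\cdot\beta=m}[B|1]_\beta,\quad b'_\lambda=\sum_\beta[B'|\lambda]_\beta.$$

*Step 1: finiteness.* Only effective classes with $0\le H\cdot\beta\le e$ and $D\cdot\beta\ge0$ contribute. We claim that $a$ and $a'_\rho$ are finite sums, and that $b$ and $b'_\lambda$ are finite sums in each degree $D\cdot\beta$.

It suffices in each case to bound the degree of $\beta$ against an ample class. This is immediate in (I). In (II), put $h=c_1(\mathcal N_{D/B})$. For $k\gg0$, the classes $kH-D$ on $A$, $kH+D$ on $B'$, and $kH+h$ on $D$ are ample. For the remaining two pairs, use $D_0-D=\pi^*h$ on $A'$ and $D-G=\pi^*h$ on $B$. These identities bound $h\cdot\pi_*\beta$ from above, and the claim follows.

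*Step 2: pairings.* By compatibility, each $O_j$ is assigned in (1) entirely to one side. So (1) identifies

$$\langle a,b\rangle,\qquad\langle a,b'_\lambda\rangle,\qquad\langle a'_\rho,b\rangle,\qquad\Gamma_{\rho\lambda}:=\langle a'_\rho,b'_\lambda\rangle$$

with finite $R$-linear combinations of absolute series of $A\#B$, $A\#B'$, $B$ and $B'$, respectively. The combinations are the same in both theories. By hypothesis, the last three pairings come from common elements of $R\otimes\mathbb C(s)$.

*Step 3: reduction modulo $\mathfrak m$.* Only classes with $H\cdot\beta=0$ survive. Hence $b'_\lambda\equiv(f^d_\lambda)_{d\ge0}$, and

$$a'_{(d,\nu)}\equiv f_\nu^d+(\text{terms in }V^T_{<d}).$$

In (I) there are no lower terms. In (II), a class with $H\cdot\beta=0$ has $D\cdot\beta=d-h\cdot\pi_*\beta\le d$, with equality exactly for the fibre classes of $A'$.

By Lemma 4, we can choose nested finite sets $I_K$ of indices $\rho$ with $d\le K$ such that the reductions of the $a'_\rho$, $\rho\in I_K$, form a basis of $V^{\rm GW}_{\le K}$. Applying Lemma 4 to $B'$, we can then choose $\Lambda_K$ so that the square matrix $\Gamma=(\Gamma_{\rho\lambda})_{I_K\times\Lambda_K}$ is invertible modulo $\mathfrak m$ in GW theory.

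The determinant of this reduction is a nonzero element of $\mathbb C(s)$. It is therefore also nonzero in PT theory, and the PT reductions of the $a'_\rho$, $\rho\in I_K$, are linearly independent. They lie in $V^{\rm PT}_{\le K}$, which has the same dimension as $V^{\rm GW}_{\le K}$. So they form a basis too.

*Step 4: conclusion.* Since $\mathfrak m$ is nilpotent, the $a'_\rho$ with $\rho\in\bigcup_KI_K$ generate $R\otimes V^T$ in both theories. For $K$ large we can thus write $a=\sum_{\rho\in I_K}r_\rho^Ta'_\rho$, with $r^T_\rho\in R\otimes\mathbb K_T$. Pairing with the $b'_\lambda$ determines the coefficients, and we obtain in both theories

$$\langle a,b\rangle=\sum_{\lambda\in\Lambda_K,\ \rho\in I_K}\langle a,b'_\lambda\rangle\,(\Gamma^{-1})_{\lambda\rho}\,\langle a'_\rho,b\rangle.\tag{2}$$

The right side is a single element of $R\otimes\mathbb C(s)$. Take the coefficient of $z^ey^nx_1\cdots x_p$. ∎

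## 5. Vanishing cohomology

We work in situation (I). Put $\mathcal H=H^*(Y_t)$ and

$$U=\ker\big((i_{A*},i_{B*}):H^*(D)\to H^{*+2}(A)\oplus H^{*+2}(B)\big).$$

We use the following standard consequences of the weight spectral sequence and the invariant cycle theorem [PS, Chapter 11].

* The monodromy is $1+N$ with $N^2=0$. The weight filtration, centred at zero, is $M_{-1}={\rm im}\,N\subset M_0=\ker N\subset M_1=\mathcal H$.
* $\ker N$ is the image of $H^*(\mathcal Y)$.
* ${\rm Gr}_1\cong U$ and ${\rm Gr}_{-1}\cong H^*(D)/U^\perp$. Up to sign, the isomorphism $N:{\rm Gr}_1\to{\rm Gr}_{-1}$ is the natural map.

In particular, the Poincaré pairing is nondegenerate on $U$. Also, every class in $\ker N$ comes from a compatible one-point class: lift it to $\mathcal Y$, and pull back its restriction to $D$ to the two caps.

**Lemma 6.** *Each $w\in U\otimes U$ determines a compatible two-point class, linearly in $w$. Its restriction $\Theta(w)$ to $Y_t^2$ satisfies*

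$$\int\Theta(w)\Theta(w')=-2\int_{D\times D}ww',\qquad\int\Theta(w)\cdot(\gamma\otimes\gamma')=0\quad\text{for }\gamma,\gamma'\in\ker N.$$

*Proof.* For a degeneration to $C\cup_DC'$, the two-point space is the blow-up of the fibre square along $C\times C$. Locally it is a small resolution of $xy=x'y'$.

The components $(C,D)^2$ and $(C',D)^2$ meet along their common exceptional divisor, a $\mathbb P^1$-bundle $p:P\to D\times D$. The component $(C,D)^2$ meets the two mixed components along the strict transforms of $C\times D$ and $D\times C$. These meet $P$ transversally in two sections $\sigma$ and $\sigma'$. The two mixed components are disjoint.

Let $j$ be the inclusion of $P$. For $C=A,B$, put

$$\theta_C=j_*p^*w.$$

For a cap $C=A',B'$, with zero section class $\zeta$, put

$$\theta_C=j_*p^*w-(\zeta\otimes1+1\otimes\zeta)\,(\pi\times\pi)^*w.$$

For $v\in U$ we have $c_1(\mathcal N_{D/A})\,v=i_A^*i_{A*}v=0$. All four normal bundles of $D$ are $\mathcal N_{D/A}^{\pm1}$, so all their first Chern classes annihilate $U$.

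The restriction of $j_*p^*w$ to $C\times D$ is $(i_{C*}\otimes1)w$. This vanishes for $C=A,B$. On a cap we have $i_{C*}v=\zeta\,\pi^*v$ for $v\in U$, and $\zeta|_D=0$, so the correction term cancels this restriction. Thus $\theta_C$ always vanishes on $C\times D$, and likewise on $D\times C$.

Next, the total transform of $C\times D$ is its strict transform plus $P$. Hence

$$c_1(\mathcal N_P)=p^*{\rm pr}_2^*c_1(\mathcal N_{D/C})-\sigma,$$

and the analogous formula holds with ${\rm pr}_1$ and $\sigma'$. It follows that

$$\theta_C|_P=-\sigma\,p^*w=-\sigma'p^*w$$

for all four $C$.

So the classes $(\theta_C,\theta_{C'},0,0)$ agree on all pairwise intersections. The Mayer–Vietoris spectral sequence of a projective snc variety degenerates at $E_2$. The collection therefore lifts to the special fibre, and hence to the total space over the disc. Choose the lifts linearly in $w$.

An integral over $Y_t^2$ is the sum of the integrals over the four components. For $C=A,B$,

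$$\int\theta_C(w)\theta_C(w')=-\int_P\sigma\,p^*(ww')=-\int_{D\times D}ww'.$$

This gives the first formula. In the second, the integrand on $P$ is pulled back from $D\times D$, so the integral vanishes. ∎

A **test class** in $\mathcal H^{\otimes r}$ is obtained by dividing the $r$ slots into singletons and pairs, placing a homogeneous element of $\ker N$ in each singleton, and placing a homogeneous $\Theta(w)$ in each pair. Let ${\rm Hdg}_r\subset\mathcal H^{\otimes r}$ be the span of the monodromy invariant classes that are Hodge classes on every $Y_t^r$, $t\ne0$.

**Lemma 7.** *An element of ${\rm Hdg}_r$ that pairs to zero with every test class is zero.*

*Proof.* The operator $N$ and the weight grading define an action of $\mathfrak{sl}_2$ on

$${\rm Gr}\,\mathcal H\cong{\rm Gr}_0\oplus(U\otimes\mathbb Q^2).$$

The action is trivial on ${\rm Gr}_0$ and $U$, and standard on $\mathbb Q^2$. The Poincaré pairing induces a nondegenerate invariant pairing on $({\rm Gr}\,\mathcal H)^{\otimes r}$.

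A monodromy invariant class $\xi\in\mathcal H^{\otimes r}$ lies in $M_0(\mathcal H^{\otimes r})$. Its image $[\xi]$ in weight zero is killed by $N$, so it is $\mathfrak{sl}_2$-invariant. The pairing of two such classes depends only on their images.

We claim that the images of the test classes span all the invariants. This is clear for $r=1$. For $r=2$, the invariants have dimension $(\dim{\rm Gr}_0)^2+(\dim U)^2$. By Lemma 6, the classes $[\Theta(w)]$ are orthogonal to ${\rm Gr}_0^{\otimes2}$, and they induce a nondegenerate pairing on $U\otimes U$. They therefore span a complement of ${\rm Gr}_0^{\otimes2}$ in the invariants. For general $r$, the claim follows from the first fundamental theorem for ${\rm SL}_2$: the invariants in $(\mathbb Q^2)^{\otimes k}$ are spanned by products of the two-slot invariant.

Now let $0\ne\xi\in{\rm Hdg}_r$ be homogeneous, of degree $2k$. It is a flat section of the Hodge bundle $F^k$, so it lies in $F^k$ of the limit mixed Hodge structure. A mixed Hodge structure of weights less than $2k$ has no nonzero rational vector in $F^k$. Hence $[\xi]\ne0$.

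By complete reducibility, the pairing is nondegenerate on the $\mathfrak{sl}_2$-invariants. So $\xi$ pairs nontrivially with some test class. ∎

## 6. Proof of Theorem 1

Call $\beta\in H_2(Y_t)$ *active* if some GW or PT invariant in class $\beta$ is nonzero. Only active classes need to be considered.

By deformation invariance, every parallel transport of an active class is effective. There are finitely many effective classes of a given $H$-degree, so the monodromy orbit of $\beta$ is finite. The monodromy is unipotent, so it fixes $\beta$. Thus the Poincaré dual of $\beta$ lies in ${\rm Hdg}_1$.

By Lemma 7 with $r=1$, a general $J\in H^2(\mathcal Y)$ takes distinct values on the active classes of degree $e$. Apply Proposition 5 in situation (I) and invert a Vandermonde matrix. We find that the series $Z_T(Y_t|\tau_{\mathbf k}(\gamma))_\beta$ match for each active $\beta$ and each test class $\gamma$.

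Now fix $\mathbf k$ and an active $\beta$. Every coefficient, in $s$ or in $u$, of the functional

$$\gamma\longmapsto Z_T(Y_t|\tau_{\mathbf k}(\gamma))_\beta$$

is the pairing with an element of ${\rm Hdg}_r\otimes\mathbb C$. Indeed, it is built from virtual classes, Chern classes and diagonals, so it is algebraic on every fibre. It is monodromy invariant by deformation invariance.

By Lemma 7, the test classes span the dual of ${\rm Hdg}_r$. So for any $\gamma$ there is a rational combination $\gamma'$ of test classes with $\gamma-\gamma'$ orthogonal to ${\rm Hdg}_r$. Replacing $\gamma$ by $\gamma'$ changes neither the PT series nor the GW series. This proves (a).

For (b), both caps in (I) have $c=1$. Lemma 4 then gives the bases in Step 3 of Proposition 5 directly in PT theory. So (2) holds there with no hypothesis, and its right side involves only absolute PT invariants of $A$, $B'$ and $B$. The reductions above recover every insertion and every curve class. ∎

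## 7. Proof of Theorem 2

**Toric bundles over curves.** Let $S$ be a toric surface. We first show that the $S$-bundle over a curve $\Sigma$ associated with any two line bundles on $\Sigma$ is good. Up to deformation, this bundle depends only on the genus $g$ and the two degrees.

On $\mathbb P^1\times\mathbb P^1$, take the pencil spanned by a general curve of bidegree $(2,g+1)$ and a union of general curves of bidegrees $(1,0)$ and $(1,g+1)$. This degenerates a genus $g$ curve to two rational curves meeting in $g+1$ points. The base points give sections, so line bundles of any degree extend over the family.

The associated $S$-bundle is a double point degeneration. Its two components are toric, and the third threefold in Theorem 1 is a union of copies of $S\times\mathbb P^1$. Theorem 1 now gives the claim.

**Blow-ups.** Let $Z\subset X$ be a point or a smooth connected curve, and use the notation of (II). If $Z$ is a point, then $B$ and $B'$ are toric. If $Z$ is a curve, then $\mathcal N_{Z/X}$ deforms to a sum of line bundles. So $B$ and $B'$ deform to bundles of the kind just treated, with fibres $\mathbb F_1$ and $\mathbb P^2$. In either case $B$ and $B'$ are good.

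If ${\rm Bl}_ZX$ is good, then $X$ is good, by Theorem 1 applied to the deformation to the normal cone of $Z$.

Conversely, suppose $X$ is good. The cohomology of ${\rm Bl}_ZX$ is spanned by pullbacks from $X$ and pushforwards from $D$. The former come from compatible classes because all four degenerations map to $X$. The latter come from classes on the zero section of $B$, extended by zero. So Proposition 5 applies to all insertions.

A curve class on ${\rm Bl}_ZX$ is determined by its image in $X$ and by $m=D\cdot\beta$. For fixed $e$ and $m$, a general $J\in H^2(X)$ separates the finitely many effective classes. Vandermonde inversion shows that ${\rm Bl}_ZX$ is good.

By weak factorization [AKMW], birational smooth projective threefolds are connected by smooth blow-ups and blow-downs through projective threefolds. This proves the theorem. ∎

Multiplying by $\mathbb P^1$ gives the corresponding statements for surfaces. Goodness of surfaces is birationally invariant. A surface that degenerates to two good surfaces meeting along a curve $D$ is good, because the third threefold in Theorem 1 is then birational to $D\times\mathbb P^2$.

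## 8. Proof of Theorem 3

### Complete intersections

**Proposition 8.** *Let $L_1,\dots,L_k$ be globally generated line bundles on a smooth projective variety $Q$. Suppose that every surface and threefold cut out by general members of the $|L_j|$, with repetitions allowed, is good. Then every smooth complete intersection surface or threefold of divisors whose classes are nonempty sums of the $L_j$ is good.*

*Proof.* By deformation invariance we may take the equations to be general. We induct on the dimension, and then on the total number of summands.

Suppose an equation $f$ has class $L'+L''$, where $L'$ and $L''$ are nonempty sums. Choose general sections $f'$ and $f''$ of these classes. Inside the zero locus of the other equations, consider the family $f'f''=tf$.

Near $t=0$, its only singularities are transverse ordinary double points along $f=f'=f''=t=0$. Blowing up $\{f'=t=0\}$ gives a double point degeneration. Its components are birational to $\{f'=0\}$ and $\{f''=0\}$, and its double locus is $\{f'=f''=0\}$. Each of these is a curve or is good by induction. Apply Theorems 1 and 2. ∎

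Taking the hyperplane classes on a product of projective spaces proves (b).

Proposition 8 also applies to double covers. Let $Y$ be a good threefold, and let $L$ be a globally generated line bundle whose general member is good. On $\mathbb P(L\oplus\mathcal O)$, the linear system of the zero section is base point free. Its general member is a copy of $Y$, and two general members meet in a general member of $|L|$. Hence every double cover of $Y$ branched along a smooth member of $|2L|$ is good.

### Fano threefolds

Rational threefolds are good by Theorem 2. By the classification ([IP, Chapter 12], [MM]; numbering as in [Bel]), every family of Fano threefolds either has a rational member or appears in the following table. One good member of each family suffices.

| Families | General member |
|---|---|
| 1-2, 1-3, 1-4, 1-13, 2-6 | complete intersection in $\mathbb P^n$ or $\mathbb P^2\times\mathbb P^2$ |
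| 1-7, 2-5, 2-11 | birational to a smooth cubic threefold |
| 1-1, 1-12, 2-3 | sextic or quartic double solid, or a blow-up of the latter |
| 2-2 | double cover of $\mathbb P^1\times\mathbb P^2$ with $L=\mathcal O(1,2)$ |
| 2-8 | double cover of ${\rm Bl}_p\mathbb P^3$ with $L=-K/2$ |
| 3-1 | double cover of $(\mathbb P^1)^3$ with $L=\mathcal O(1,1,1)$ |
| 1-5 | complete intersection of type $(1,1,2)$ in ${\rm Gr}(2,5)$ |
| 1-11, 2-1 | sextic in $\mathbb P(1,1,1,2,3)$, or a blow-up of it |

The first two rows follow from (b) and Theorem 2. In the next four rows, the base of the double cover is toric, and $L$ is very ample with rational general member. For 1-5, apply Proposition 8: the general linear sections of ${\rm Gr}(2,5)$ of dimensions 2 and 3 are rational.

For the last row, let $\xi$ and $\eta$ be the coordinates of weights 2 and 3. Consider

$$X_0:\quad\eta(\eta+g)=\xi(\xi^2+f),$$

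where $g$ and $f$ are general ternary forms of degrees 3 and 4. This sextic avoids the singular points of the ambient space. By Bertini's theorem it is smooth away from the plane $\xi=\eta=0$. On that plane its singularities are the twelve nodes $f=g=0$.

Setting $v=\eta/\xi$ gives $v(v\xi+g)=\xi^2+f$. So $X_0$ is birational to the double solid branched along $v^4+4vg-4f=0$. This quartic is smooth for $g=0$, hence for general $g$. The resolutions of $X_0$ are therefore good.

Smooth $X_0$ in a general pencil, make a base change of order two, and blow up the twelve nodes of the total space. The special fibre is a resolution of $X_0$, glued to twelve quadric threefolds along quadric surfaces. By Theorems 1 and 2, the smooth sextic is good. This proves (a).

### Smooth minimal models

Let $X$ be connected with $K_X$ nef. If $d_\beta<0$, both virtual classes vanish. So suppose $\beta\ne0$ and $d_\beta=0$.

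Every component of an effective cycle of class $\beta$ then has $c_1$-degree zero. Pardon's theorem [Par, §1.4] gives the primary correspondence whenever all such components have nonnegative $c_1$-degree. Hence the series $Z_T(X|1)_\beta$ match. It remains to add descendents.

Let $\tau=\prod\tau_{k_j}(\gamma_j)$ with each $\gamma_j$ homogeneous, and with $\gamma_j=1$ when its degree is zero. The next two computations hold on any threefold, connected or not, when $d_\beta=0$.

*The PT side.* The virtual class has dimension zero, and $\tau_k(\gamma)$ is a cohomology class of degree $2k-2+\deg\gamma$. So only the factors $\tau_0(\delta)=\delta\cdot\beta$, for $\delta\in H^2$, and $\tau_1(1)=n$ contribute. Thus

$$Z_{\rm PT}(X|\tau)_\beta=\Psi\,Z_{\rm PT}(X|1)_\beta,$$

where $\Psi$ is either zero or a product of numbers $\delta\cdot\beta$ and copies of $q\partial_q=-i\partial_u$.

*The GW side.* The virtual class is pulled back from the unmarked moduli space, where it has dimension zero. We may therefore integrate over the fibres of the forgetful map. On such a fibre, the evaluation maps factor through a fixed curve.

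For $\ell\ge2$, the small diagonal of $X^\ell$ pulls back to zero on the $\ell$-th power of a curve, since $3(\ell-1)>\ell$. So only partitions $\hat\alpha_S$ with one part contribute to $\overline\tau$.

By dimension, any remaining nonempty monomial with nonzero invariant contains either $\tau_1(1)$ or some $\tau_0(\gamma)$ with $\deg\gamma\le2$. The dilaton, string and divisor equations, and the analogous equation for $H^1$, remove these factors one at a time. The result is a universal polynomial in the genus times the unmarked invariant. Hence

$$Z_{\rm GW}(X|\tau)_\beta=\Phi\,Z_{\rm GW}(X|1)_\beta,\qquad\Phi\in\mathbb C((u))[\partial_u].$$

The operator $\Phi$ depends only on the $k_j$, the degrees of the $\gamma_j$, and the numbers $\int_\beta\gamma_j$ and $\int_\beta\gamma_j\gamma_l$. Chern classes do not enter, because $\int_\beta c_1=0$.

*Comparison.* We show $\Phi=\Psi$ by testing on good threefolds.

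Let $X'=\Sigma\times\mathbb P^2$ with $\Sigma$ elliptic, in the class $[\Sigma]$. It is good by §7, and its GW series is $Z'=3+O(u^2)$. Let $X''$ be the toric threefold $\mathbb P(\mathcal O(-1)^2\oplus\mathcal O)$ over $\mathbb P^1$, in the class of the zero section. Its GW series is $Z''=u^{-2}+\cdots$. Both classes have $d_\beta=0$.

Take the disjoint union of $k$ copies of $X'$ and $n$ copies of $X''$, with the sum of these classes. For a fixed large $k$, classes on the copies of $X'$ realize the given numbers $\int_\beta\gamma_j$ in degree two and the given skew form $\int_\beta\gamma_j\gamma_l$ in degree one. Since the union is good,

$$(\Phi-\Psi)\big((Z')^k(Z'')^n\big)=0\qquad\text{for all }n\ge0.$$

These series are linearly independent over $\mathbb C$. A nonzero linear differential operator has finite dimensional kernel, so $\Phi=\Psi$. The descendent series of $X$ therefore match. This proves (c) for $X$, and Theorem 2 extends all three parts to birational models. ∎
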